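\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\twr}{twr}

\title{Lower bounds for the chromatic number of finite projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi_q(t;n)$ be the least number of colors in a coloring of the points of $\PG(n-1,q)$ without a monochromatic $(t-1)$-dimensional subspace, and let $R_q(t;k)$ be the associated vector space Ramsey number. It is known that $\chi_q(t;n)=O(n)$, but apart from the case $q=t=2$ the known lower bounds are iterated logarithms or weaker. We prove that
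\[
\chi_p(2;n)\ge \exp\bigl(c(\log n)^c\bigr)
\]
for every prime $p$ and large $n$, where $c=c(p)>0$. Equivalently, $R_p(2;k)$ is at most quasipolynomial in $k$. For ternary lines and for Fano planes we obtain polynomial bounds: $R_3(2;k)\le k^C$ and $R_2(3;k)\le k^C$. The main tool is an inverse theorem for Gowers norms on a regular polynomial variety, with a correlation bound that does not depend on the codimension of the variety.

We also show that, for all $q$ and $t$, the number $R_q(t;k)$ is bounded by a tower whose height does not depend on $k$. This answers a question of Bishnoi and Kucheriya.
\end{abstract}

\section{Introduction}

Let $q$ be a prime power and let $t\ge2$. We write $\chi_q(t;n)$ for the least number of colors with which the points of $\PG(n-1,q)$ can be colored so that no projective subspace of dimension $t-1$ is monochromatic. For lines we abbreviate $\chi_q(n)=\chi_q(2;n)$. The multicolor vector space Ramsey number is the inverse function
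\[
R_q(t;k)=\min\{n:\chi_q(t;n)>k\}.
\]
It is finite by the theorem of Graham, Leeb and Rothschild \cite{GLR}.

Bishnoi, Cames van Batenburg and Ravi \cite{BCR} proved upper bounds on $\chi_q(t;n)$ that are linear in $n$. For binary lines, Schur's argument gives $\chi_2(n)\ge(1-o(1))n/\log n$, so there the gap is only logarithmic. They asked for the order of growth in the other cases, and whether it is linear \cite[Problems 2 and 3]{BCR}.

In those cases the gap is enormous. Frederickson and Yepremyan \cite{FY} bounded $R_2(t;k)$ and $R_3(t;k)$ by towers of height linear in $k$. For ternary lines this gives only $\chi_3(n)=\Omega(\log^*n)$. Bishnoi and Kucheriya \cite{BK} removed the dependence of the height on $k$ when $q=2$. For Fano planes their bound is doubly exponential, and gives $\chi_2(3;n)=\Omega(\log\log n/\log\log\log n)$. For $q>3$ the available bounds come from the Hales--Jewett theorem \cite{Shelah,Spencer}.

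\emph{In this paper} we replace these bounds, for lines over every prime field, by a quasipolynomial one. Logarithms are to base $2$, and $k\ge2$ throughout.

\begin{theorem}\label{thm:lines}
For every prime $p$ there is a constant $C$ such that
\[
R_p(2;k)\le \exp\bigl(C(\log k)^C\bigr).
\]
Consequently, $\chi_p(n)\ge\exp(c(\log n)^c)$ for some $c=c(p)>0$ and all large $n$.
\end{theorem}

In the first open case of each of the two problems from \cite{BCR}, we show that the growth is polynomial.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C$ such that
\[
R_3(2;k)\le k^C\qquad\text{and}\qquad R_2(3;k)\le k^C .
\]
Consequently, $\chi_3(n)=n^{\Theta(1)}$ and $\chi_2(3;n)=n^{\Theta(1)}$.
\end{theorem}

\emph{For general fields and subspaces}, a simpler form of the argument applies. Put $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$. Bishnoi and Kucheriya \cite[Section 4]{BK} asked whether $R_3(t;k)$ is bounded by a tower of height independent of $k$. This holds over every finite field.

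\begin{theorem}\label{thm:all}
For every prime power $q$ and every $t\ge2$ there is an $h$ such that $R_q(t;k)\le\twr_h(k)$.
\end{theorem}

These results do not decide whether the growth is exactly linear in any case.

Our proofs are iterations in which each color keeps its own structured set, as in the work of Shkredov \cite{Shkredov}, Chapman and Prendiville \cite{CP}, and Sanders \cite{Sanders}. The last two papers give doubly exponential bounds for the analogous problems in the integers. To see what stands in the way of a polynomial bound, take $k$ generic quadratic forms $Q_i$ and color $x$ by the first $i$ with $Q_i(x)\ne0$. Color $i$ is dense only on the variety $Q_1=\dots=Q_{i-1}=0$. An argument that passes to a linear subspace of this variety at each step loses at least half of the dimension each time, so it cannot give a subexponential bound.

We therefore stay on the variety. The difficulty is that a variety of codimension $m$ has density about $p^{-m}$, so the usual inverse theorems for Gowers norms give correlations that are exponentially small in $m$. Theorem~\ref{thm:relative} removes this loss. We apply the usual inverse theorem on random flats inside the variety, and show that the polynomials found on the different flats can be replaced by one polynomial on the whole space, with essentially the same correlation.

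We rely on the inverse theorems of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2} and of Mili\'cevi\'c \cite{Mil26}, and on the relative rank of Lampert and Ziegler \cite{LZ}. The regularization in Section~\ref{sec:ramsey} is adapted from \cite{LZ}. Theorem~\ref{thm:relative} is related to the extension theorems of Kazhdan and Ziegler \cite{KZ} for weakly polynomial functions. Transferring structure from sampled flats one degree at a time, so that losses affect only lower degrees, is also a feature of OpenAI's work on arithmetic progressions \cite{OpenAI}, although no result of that paper is used here.

Section~\ref{sec:flats} collects the tools and counts flats in regular varieties. Section~\ref{sec:inverse} proves the inverse theorem on such varieties. Theorems~\ref{thm:lines} and~\ref{thm:poly} are proved in Section~\ref{sec:ramsey}, and Theorem~\ref{thm:all} in Section~\ref{sec:general}. Section~\ref{sec:further} lists open problems.

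\section{Flats in regular varieties}\label{sec:flats}

In Sections~\ref{sec:flats}--\ref{sec:ramsey} we treat two situations together:
\[
p\text{ is an odd prime},\ t=2,\ s=p-1;\qquad\text{or}\qquad p=2,\ t=3,\ s=2.
\]
We put $V=\F_p^n$, and implied constants depend only on $p$. A function is \emph{bounded} if its absolute value is at most $1$. We write $e(a)=\exp(2\pi ia/p)$ and $\bias(Q)=|\E_x\,e(Q(x))|$.

\subsection{Tools}

Let $\partial_uf(x)=f(x+u)\overline{f(x)}$. The Gowers norms are given by $\|f\|_{U^d}^{2^d}=\E\,\partial_{u_1}\cdots\partial_{u_d}f(x)$. If $b_1,\dots,b_d$ are bounded functions of $(z_1,\dots,z_d)$ and $b_i$ does not depend on $z_i$, then $d$ applications of Cauchy--Schwarz give, for every $z_0$,
\begin{equation}\label{eq:box}
\bigl|\E_{z_1,\dots,z_d}\,f(z_0+z_1+\dots+z_d)\,b_1\cdots b_d\bigr|\le\|f\|_{U^d}.
\end{equation}
In particular, $|\E\,f\,e(Q)|\le\|f\|_{U^d}$ when $\deg Q<d$. We use the following converse, which is from \cite{GGMT1,GGMT2} for $s=2$ and from \cite{Mil26} for $s+1\le p$.

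\begin{theorem}\label{thm:inverse}
There is a constant $C$ with the following property. Put $\kappa(\delta)=(\delta/2)^C$ if $s=2$, and $\kappa(\delta)=\exp(-C\log^C(2/\delta))$ otherwise. If $f$ is a bounded function on a finite $\F_p$-vector space and $\|f\|_{U^{s+1}}\ge\delta$, then $|\E\,f\,e(Q)|\ge\kappa(\delta)$ for some polynomial $Q$ of degree at most $s$.
\end{theorem}

A \emph{tower} of height $h\le s$ is a sequence $\cP=(\cP_1,\dots,\cP_h)$, whose \emph{layer} $\cP_j$ is a list of $m_j\ge0$ homogeneous polynomials of degree $j$. An \emph{atom} is the set obtained by prescribing the values of all these polynomials. For a homogeneous polynomial $G$, the relative rank $\rk_\cP(G)$ is the least $\rho$ for which there is a homogeneous identity
\begin{equation}\label{eq:rank}
G=\sum_{a=1}^\rho A_aA'_a+\sum_{P\in\cP}P\,C_P
\end{equation}
with all $A_a,A'_a$ of positive degree. It is infinite if there is no such identity.

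Let $K\ge2s$ be an integer. The tower is \emph{$(B,K)$-regular} if, for each $j$, every nontrivial linear combination of $\cP_j$ has rank greater than
\[
(m_j+\dots+m_h+K)^B
\]
relative to $(\cP_1,\dots,\cP_{j-1})$. It is essential that this threshold does not involve the sizes of the lower layers.

\begin{theorem}[Lampert and Ziegler {\cite[Section 2]{LZ}}]\label{thm:LZ}
Suppose that $s<p$. There is a constant $B_0$ such that every atom $X$ of a $(B_0,K)$-regular tower $\cP$ with $m$ polynomials has the following properties.
\begin{enumerate}
\item[(a)] The density of $X$ is $(1+\theta)p^{-m}$ with $|\theta|\le p^{-K}$.
\item[(b)] If $\deg G\le s$ and $|\E_X\,e(G)|\ge p^{-K}$, then the top homogeneous part of $G$ has rank at most $K^{B_0}$ relative to $\cP$.
\end{enumerate}
\end{theorem}

For the empty tower, part (b) is due to Janzer \cite{Janzer} and Mili\'cevi\'c \cite{Mil19}. It says that a polynomial $Q$ of degree at most $d$, where $1\le d\le s$, with $\bias(Q)\ge p^{-K}$ can be written as
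\begin{equation}\label{eq:biased}
Q=\sum_{b=1}^{d-1}\sum_{a=1}^{\rho}A_{a,b}A'_{a,b}+Q',\qquad \deg A_{a,b}\le b,\quad \deg A'_{a,b}\le d-b,\quad \deg Q'\le d-1,
\end{equation}
with $\rho\le K^{O(1)}$. For $p=s=2$ this follows from the classification of quadratic forms.

\subsection{Types and flats}

We regard a tuple $y=(y_1,\dots,y_r)\in V^r$ as the linear map $y(z)=\sum z_iy_i$. For a homogeneous polynomial $P$ we expand, formally,
\[
P(y(z))=\sum_{|\alpha|=\deg P}P_\alpha(y)\,z^\alpha .
\]
A \emph{type} $\tau$ on $\F_p^r$ assigns to each $P\in\cP$ a homogeneous polynomial $\tau_P(z)$ of the same degree, possibly zero. Its \emph{class} is
\[
\Omega(\tau)=\{y\in V^r: P\circ y=\tau_P\text{ for all }P\in\cP\}.
\]
Thus a class is defined by prescribing all the values $P_\alpha(y)$. For $r=1$ the classes are the atoms. A type can be pulled back along a linear map $T$, and we denote the result by $\tau\circ T$.

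Let $X$ be the atom on which each $P$ takes the value $b_P$. We write $\Fl_D(X)$ for the class of tuples $(x,u_1,\dots,u_D)$ with
\[
P(z_0x+z_1u_1+\dots+z_Du_D)=b_Pz_0^{\deg P}\qquad(P\in\cP).
\]
We call such a tuple a \emph{flat}, and identify it with the affine map $\varphi(z)=x+\sum z_iu_i$ from $\F_p^D$ to $X$. For a function $g$ on $X$, put
\[
\cU_X(g)=\E_{(x,u_1,\dots,u_{s+1})\in\Fl_{s+1}(X)}\,\partial_{u_1}\cdots\partial_{u_{s+1}}g(x).
\]

\begin{lemma}\label{lem:count}
There is a constant $B_1$ such that the following hold for every $(B_1,K)$-regular tower $\cP$.
\begin{enumerate}
\item[(a)] Let $r\le4K$, and let $\cA$ be a set of multi-indices of length $r$ containing all unit vectors. Prescribe the values $P_\alpha(y)$ for all $P\in\cP$ and $\alpha\in\cA$ with $|\alpha|=\deg P$. If this gives $\mu$ equations, then the solutions have density $(1+O(p^{-5K}))p^{-\mu}$ in $V^r$.
\item[(b)] Let $X$ be an atom, let $G$ be homogeneous of degree $d$ with $2\le d\le s$, and let $\alpha=(0,1,\dots,1)$. If $\max(m_h,2s)\le K'\le K$ and $|\E_{\varphi\in\Fl_d(X)}\,e(G_\alpha(\varphi))|\ge p^{-K'}$, then $\rk_\cP(G)\le (K')^{O(1)}$.
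\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $s<p$. The polynomials $P_\alpha$ with $\alpha\in\cA$ form a tower $\cP^\cA$ on $V^r$, with at most $m_jr^j$ members in layer $j$. Suppose that a polynomial on $V^r$ has rank $\rho$ relative to the first $i$ layers of $\cP^\cA$, and that its component of multidegree $\alpha$ is $G_\alpha$. Take the components of multidegree $\alpha$ in \eqref{eq:rank}. Each product $A_aA_a'$ contributes at most $2^s$ products. Now substitute $y_1=\dots=y_r$. Each $P_\beta$ becomes a multiple of $P$, and $G_\alpha$ becomes $G$ times a multinomial coefficient, which is nonzero because $s<p$. Hence $G$ has rank at most $2^s\rho$ relative to the first $i$ layers of $\cP$.

A nontrivial combination of layer $j$ of $\cP^\cA$ has a component $G_\alpha$ in which $G$ is a nontrivial combination of $\cP_j$. So $\cP^\cA$ is $(B_0,5K)$-regular if $B_1$ is large enough. Part (a) follows from Theorem~\ref{thm:LZ}(a). Part (b) follows from Theorem~\ref{thm:LZ}(b) with parameter $K'$, together with the previous paragraph.

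Now let $p=s=2$, and let $W$ be the common kernel of $\cP_1$. The linear equations are independent and define a coset of $W^r$. A quadratic form whose polar form on $W$ has rank $2\rho$ has rank at most $\rho+1$ relative to $\cP_1$. A quadratic polynomial whose polar form has rank $2\rho$ has bias at most $2^{-\rho}$. Given a nontrivial combination of the $P_\alpha$ with $P\in\cP_2$, some block of its polar form on $W^r$ is the polar form of a nontrivial combination of $\cP_2$. Its bias on the coset is therefore at most $2^{1-(m_2+K)^{B_1}}$. Expanding the at most $m_2r^2$ quadratic equations in characters proves (a).

For (b), the same expansion gives a combination of $G_\alpha$ and the $P_\beta$, with coefficient $1$ on $G_\alpha$, whose bias on the coset is at least $2^{-O(K')}$. Its polar form has rank $O(K')$. The $(u_1,u_2)$ block of that form is the polar form of $G$ plus a combination of $\cP_2$. Hence $\rk_\cP(G)=O(K')$.
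\end{proof}

\begin{lemma}\label{lem:sample}
Let $\cP$ be $(B_1,K)$-regular, let $X$ be an atom, and let $g$ be a bounded function on $X$.
\begin{enumerate}
\item[(a)] Let $\tau$ be a type on $\F_p^r$ with $r\le2K$, and let $T:\F_p^{r'}\to\F_p^r$ be linear and injective. If $y$ is uniform on $\Omega(\tau)$, then $y\circ T$ is within total variation distance $O(p^{-K})$ of uniform on $\Omega(\tau\circ T)$.
\item[(b)] $\E_{\varphi\in\Fl_K(X)}\bigl|\E_z\,g(\varphi(z))-\E_Xg\bigr|^2=O(p^{-K})$.
\item[(c)] $\E_{\varphi\in\Fl_K(X)}\|g\circ\varphi\|_{U^{s+1}}^{2^{s+1}}=\cU_X(g)+O(p^{-K})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After a change of basis, $T$ is the inclusion of the first $r'$ coordinates. For $y'\in\Omega(\tau\circ T)$, let $\omega(y')$ be the number of its extensions to $\Omega(\tau)$. Let $\mu$ and $\mu'$ be the numbers of equations defining the two classes. Then $\sum\omega(y')^2$ counts the solutions of a system as in Lemma~\ref{lem:count}(a), with $2r-r'$ vectors and $2\mu-\mu'$ equations. Hence $\E\,\omega^2=(1+O(p^{-5K}))(\E\,\omega)^2$, and (a) follows.

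(b) Let $\tau$ be a type on $\F_p^2$ whose class lies in $X\times X$. Let $\nu$ be the indicator of the class, multiplied by $p^\mu$, where $\mu$ is the number of equations involving both vectors. By Lemma~\ref{lem:count}(a), the average of a product of copies of $\nu$ over the edges of any subgraph of a $4$-cycle is $1+O(p^{-5K})$. So the $4$-cycle average of $\nu-1$ is $O(p^{-5K})$. Two applications of Cauchy--Schwarz give
\[
\E_{(y_1,y_2)\in\Omega(\tau)}\,g(y_1)\overline{g(y_2)}=|\E_Xg|^2+O(p^{-K}).
\]
For $z\ne z'$, part (a) shows that $(\varphi(z),\varphi(z'))$ is almost uniform on such a class. Since $z=z'$ has probability $p^{-K}$, expanding the square proves (b).

(c) A random affine map $\F_p^{s+1}\to\F_p^K$ is injective with probability $1-O(p^{-K})$. By (a), its composition with $\varphi$ is almost uniform on $\Fl_{s+1}(X)$.
\end{proof}

\section{An inverse theorem on regular varieties}\label{sec:inverse}

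\begin{theorem}\label{thm:relative}
There is a constant $B_2$ with the following property. Let $X$ be an atom of a $(B_2,L)$-regular tower, and let $g$ be a bounded function on $X$ with $|\cU_X(g)|\ge\delta\ge p^{-L}$. Then there is a polynomial $G$ on $V$ of degree at most $s$ such that
\[
|\E_X\,g\,e(G)|\ge\kappa(\delta/4)/4 .
\]
\end{theorem}

\begin{proof}
We use induction on the height $h$, allowing $B_2$ to increase with $h$. For $h=0$ this is Theorem~\ref{thm:inverse}. Let $h\ge1$, let $X'\supseteq X$ be the atom of the tower with its last layer removed, and put $M=L+m_h$.

Call a quantity \emph{large} if its absolute value is at least $p^{-M^{O(1)}}$. A family of flats is large if its proportion among all flats is large. In each step below, the exponent in the conclusion depends only on $p$ and on the exponents in the hypotheses. Note that $\kappa(\eta)$ is large whenever $\eta$ is large. The steps are nested to bounded depth, so we can fix $K=M^C$, with $C$ a constant, such that $p^{-K}$ is negligible compared with every large quantity that occurs.

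For every $B$, a $(B(C+1),L)$-regular tower is $(B,K)$-regular, and so is its truncation. Thus, by choosing $B_2$ suitably, we may use Lemmas~\ref{lem:count} and~\ref{lem:sample} with parameter $K$ on both $X$ and $X'$, and the induction hypothesis with parameter $K$ on $X'$.

\medskip
\noindent\emph{Step 1: If $f$ is bounded on $X$ and $\cU_X(f)$ is large, then $\E_X\,f\,e(G)$ is large for some polynomial $G$ of degree at most $s$.}

Extend $f$ by zero to $X'$. The set $\Fl_{s+1}(X)$ is cut out of $\Fl_{s+1}(X')$ by $O(m_h)$ equations. By Lemma~\ref{lem:count}(a), its relative density is large. Expanding these equations in characters, we find a combination $\Gamma$ of the polynomials $P_\alpha$, $P\in\cP_h$, such that
\[
\E_{(x,u)\in\Fl_{s+1}(X')}\,\partial_{u_1}\cdots\partial_{u_{s+1}}f(x)\;e(\Gamma(x,u))
\]
is large. By Lemma~\ref{lem:sample}(a), we may generate $(x,u)$ by composing a random $\psi\in\Fl_K(X')$ with a random affine map $\F_p^{s+1}\to\F_p^K$. Each $P_\alpha$ has degree at most $s$, so it omits one of $u_1,\dots,u_{s+1}$. So does each factor of the derivative other than $f(x+u_1+\dots+u_{s+1})$. Applying \eqref{eq:box} inside $\psi$ shows that $\E_\psi\|f\circ\psi\|_{U^{s+1}}$ is large.

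By Lemma~\ref{lem:sample}(c), $\cU_{X'}(f)$ is large. The induction hypothesis gives $G$ with $\E_{X'}f\,e(G)$ large. Since $f$ is supported on $X$, the average over $X$ is at least as large in absolute value.

\medskip
\noindent\emph{Step 2: Let $1\le d\le s$, let $f$ be bounded on $X$, and let $\cF\subseteq\Fl_K(X)$ be large. Suppose that each $\varphi\in\cF$ has a polynomial $Q_\varphi$ on $\F_p^K$ of degree at most $d$ with $\E_z\,f(\varphi(z))e(Q_\varphi(z))$ large. Then there is a polynomial $G$ on $V$ of degree at most $d$ such that $\bias(Q_\varphi-G\circ\varphi)$ is large for all $\varphi$ in a large subfamily of $\cF$.}

For $\varphi\in\cF$, choose $\zeta_\varphi$ of modulus $1$ that makes the given correlation positive. For $\varphi\notin\cF$, put $\zeta_\varphi=0$ and $Q_\varphi=0$. With $\varphi$ and $z$ uniform, define the bounded function
\[
H(x)=\E\bigl[\zeta_\varphi\,e(Q_\varphi(z))\bigm|\varphi(z)=x\bigr],
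\]
taking $H(x)=0$ if the event is empty. By Lemma~\ref{lem:sample}(a), every bounded $f'$ satisfies
\begin{equation}\label{eq:dual}
\E_X\,f'H=\E_\varphi\,\zeta_\varphi\,\E_z\,f'(\varphi(z))\,e(Q_\varphi(z))+O(p^{-K}).
\end{equation}
Taking $f'=f$ shows that $\E_X|H|^2$ is large. Taking $f'=\overline H$ then shows that $\E_\varphi\|H\circ\varphi\|_{U^{s+1}}$ is large, and hence so is $\cU_X(H)$. (This is the dual function device familiar from \cite{PP}.) By Step~1 there is a polynomial $G$ of some degree $d'\le s$ with $\E_X\,H\,e(-G)$ large. By \eqref{eq:dual},
\[
\E_\varphi\,1_\cF(\varphi)\,\bias(Q_\varphi-G\circ\varphi)\quad\text{is large.}
\]
If $d'\le d$, we are done.

Otherwise $\|e(G\circ\varphi)\|_{U^{d'}}\ge\bias(Q_\varphi-G\circ\varphi)$, so $\E_\varphi\|e(G\circ\varphi)\|_{U^{d'}}^{2^{d'}}$ is large. Let $\widetilde G$ be the top homogeneous part of $G$. The $d'$-fold additive derivative of $G$ is $\widetilde G_{(0,1,\dots,1)}$. Lemmas~\ref{lem:sample}(a) and~\ref{lem:count}(b) therefore give $\rho=\rk_\cP(\widetilde G)\le M^{O(1)}$. The members of $\cP$ are constant on $X$, so \eqref{eq:rank} gives
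\[
G=\sum_{a=1}^\rho A_aA_a'+G'\quad\text{on }X,
\]
where $A_a$, $A'_a$ and $G'$ all have degree less than $d'$. Expand $e(-\sum A_aA'_a)$ in the $p^{2\rho}$ characters of the values of the $A_a$ and $A_a'$. We find that $H$ has large correlation on $X$ with a polynomial phase of degree less than $d'$. After at most $s$ repetitions the degree is at most $d$.

\medskip
\noindent\emph{Step 3: Let $N\le M^{O(1)}$, let $d_1,\dots,d_N\le d\le s$, let $\Psi:X\times\F_p^N\to[-1,1]$, let $\gamma\in\mathbb R$, and let $\varepsilon>0$ be large. Suppose that each $\varphi$ in a large family $\cF\subseteq\Fl_K(X)$ has a tuple of polynomials $Q_\varphi=(Q_{\varphi,1},\dots,Q_{\varphi,N})$ with $\deg Q_{\varphi,i}\le d_i$ and}
\[
\E_z\,\Psi(\varphi(z),Q_\varphi(z))\ge\gamma .
\]
\emph{Then there is a tuple $Q$ of polynomials on $V$ with $\deg Q_i\le d_i$ and $\E_{x\in X}\Psi(x,Q(x))\ge\gamma-\varepsilon$.}

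We use induction on $d$. If $d=0$, the tuples $Q_\varphi$ are constant, and they take the same value on a large subfamily. Lemma~\ref{lem:sample}(b) and Chebyshev's inequality give the claim.

Let $d\ge1$, and number the coordinates so that $d_i=d$ exactly when $i\le N'$. Write $\Psi(x,a)=\sum_{\xi\in\F_p^N}\Psi_\xi(x)e(\xi\cdot a)$, where each $\Psi_\xi$ is bounded. Call $\xi$ \emph{heavy} for $\varphi$ if
\[
\bigl|\E_z\,\Psi_\xi(\varphi(z))\,e(\xi\cdot Q_\varphi(z))\bigr|\ge\varepsilon p^{-N}/2 .
\]
Project the heavy vectors to their first $N'$ coordinates, and choose heavy $\xi^1,\dots,\xi^\ell$ whose projections form a basis of the span of all the projections. There are at most $(N+1)p^{N^2}$ possible choices, so on a large subfamily the choice is the same. Restrict to this subfamily.

Complete the projections to a basis of $\F_p^{N'}$ using vectors $\xi^{\ell+1},\dots,\xi^{N'}$ supported on the first $N'$ coordinates. For $i\le N'$, replace the coordinate $a_i$ by $\xi^i\cdot a$. This change of variables and its inverse both respect the degree bounds. In the new coordinates the unit vectors $e_1,\dots,e_\ell$ are heavy, and every heavy vector vanishes in positions $\ell+1,\dots,N'$. Let $\Psi'$ be the average of $\Psi$ over the coordinates $\ell+1,\dots,N'$. Only terms that are not heavy have been discarded, so
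\[
\E_z\,\Psi'(\varphi(z),Q_\varphi(z))\ge\gamma-\varepsilon/2\qquad(\varphi\in\cF).
\]

Let $\eta$ be the proportion of flats in $\cF$, and fix $i\le\ell$. Apply Step~2 to $\Psi_{e_i}$ and the polynomials $Q_{\varphi,i}$, and remove the subfamily that it provides. Repeat until the proportion of flats remaining is less than $\eta/(2N)$. Every application has the same thresholds, so there is a large $\eta'$ such that each application removes a proportion at least $\eta'$ and yields bias at least $\eta'$. In particular, at most $1/\eta'$ polynomials are produced.

Do this separately for each $i\le\ell$. By the pigeonhole principle there are polynomials $G_1,\dots,G_\ell$ on $V$ of degree at most $d$, and a subfamily of proportion at least $\eta(\eta')^\ell/2$, on which
\[
\bias(Q_{\varphi,i}-G_i\circ\varphi)\ge\eta'\qquad(i\le\ell).
\]
This subfamily is large. On it, \eqref{eq:biased} gives
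\begin{equation}\label{eq:formula}
Q_{\varphi,i}=G_i\circ\varphi+\sum_{b=1}^{d-1}\sum_{a=1}^\rho A_{\varphi,i,a,b}A'_{\varphi,i,a,b}+Q'_{\varphi,i}\qquad(i\le\ell),
\end{equation}
with the degree bounds stated there and a common $\rho\le M^{O(1)}$.

Substitute the right side of \eqref{eq:formula} into $\Psi'$. The result is a fixed function of the point $x=\varphi(z)$ and of the values of $M^{O(1)}$ polynomials of degree at most $d-1$. These are the $A$, $A'$ and $Q'$, together with the $Q_{\varphi,i}$ for $i>N'$. By induction, they can all be replaced by polynomials on $V$ with the same degree bounds, at a cost of $\varepsilon/2$. Formula \eqref{eq:formula} then defines polynomials $Q_1,\dots,Q_\ell$ on $V$ of degree at most $d$, and $\E_X\Psi'(x,Q(x))\ge\gamma-\varepsilon$. Finally, $\Psi'$ is an average over the coordinates $\ell+1,\dots,N'$, so we may take $Q_{\ell+1},\dots,Q_{N'}$ to be suitable constants.

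\medskip
\noindent\emph{Step 4: Conclusion.}

By Lemma~\ref{lem:sample}(c), at least a proportion $\delta/4$ of the flats $\varphi\in\Fl_K(X)$ satisfy $\|g\circ\varphi\|_{U^{s+1}}\ge\delta/4$. Put $\kappa=\kappa(\delta/4)$. For each such flat, Theorem~\ref{thm:inverse} gives a polynomial $Q_\varphi$ of degree at most $s$ with $|\E_z\,g(\varphi(z))e(Q_\varphi(z))|\ge\kappa$. For some $\zeta\in\{\pm1,\pm i\}$, a quarter of these correlations have real part at least $\kappa/2$ after multiplication by $\zeta$. Apply Step~3 with $N=1$, $\Psi(x,a)=\operatorname{Re}(\zeta g(x)e(a))$, $\gamma=\kappa/2$ and $\varepsilon=\kappa/4$.
\end{proof}

\section{Lower bounds for lines and Fano planes}\label{sec:ramsey}

Put $q=p$ and $r=t-1$. We keep the letter $q$ in the parts that are reused in Section~\ref{sec:general}. Fix a $k$-coloring of $\PG(n-1,q)$ without a monochromatic $r$-dimensional projective subspace. Let $S_c\subseteq V\setminus\{0\}$ be the set of vectors whose point has color $c$.

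\subsection{The potential}

For $1\le l\le r$, put $\Lambda_l=e_l+\langle e_{l+1},\dots,e_r\rangle\subseteq\F_q^r$, and let $\Lambda=\bigcup_l\Lambda_l$. The vectors $(v,\lambda)$ with $v\in\Lambda$ and $\lambda\in\F_q$, together with $(0,1)$, represent the points of $\PG(r,q)$. For a nonempty set $\Omega\subseteq V^r$ define
\[
\alpha_c(\Omega,v)=\Pr_{x\in\Omega}\bigl[x(v)\in S_c\bigr],\qquad
\Phi_c(\Omega)=\sum_{l=1}^rw^l\,\E_{v\in\Lambda_l}\,\alpha_c(\Omega,v)^2,\qquad w=\frac1{32q^rk^2}.
\]

\begin{lemma}\label{lem:split}
In every partition of $\Omega$, some cell $\Omega'$ has $\Phi_c(\Omega')\ge\Phi_c(\Omega)$. Suppose moreover that, for some $v\in\Lambda$, the numbers $\alpha_c(\Omega',v)$ have variance at least $\theta$ when the cells are weighted by size. Then some cell has $\Phi_c(\Omega')\ge\Phi_c(\Omega)+w^rq^{-r}\theta$.
\end{lemma}

\begin{proof}
For each $v$, the weighted mean of $\alpha_c(\Omega',v)^2$ equals $\alpha_c(\Omega,v)^2$ plus the variance.
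\end{proof}

A \emph{state} consists of a tower $\cP$ of height $s$ and, for each color $c$, a nonempty class $\Omega_c=\Omega(\tau_c)\subseteq V^r$. Its \emph{potential} is $\sum_c\Phi_c(\Omega_c)$, which lies in $[0,1]$. We write $Z$ for the atom containing $0$. The first operation on states repairs a failure of regularity.

\begin{lemma}\label{lem:reduce}
Suppose that a nontrivial combination of $\cP_j$ has finite rank $\rho$ relative to the lower layers. Then there is a state with at least the same potential in which layer $j$ has one polynomial fewer, the higher layers are unchanged, and at most $2\rho+O(k)$ polynomials have been added to the lower layers.
\end{lemma}

\begin{proof}
An invertible linear change of $\cP_j$ does not affect the classes, so we may assume that the combination is a member $G$ of $\cP_j$. Write $G$ as in \eqref{eq:rank}, using only the lower layers. Delete $G$, and add all the $A_a$ and $A_a'$. For every color $c$ and every multi-index $\beta$ with $1\le|\beta|<j$, also add
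\[
C_{c,\beta}=\sum_{P\in\cP_{|\beta|}}\bigl(\text{coefficient of $z^\beta$ in }(\tau_c)_P\bigr)\,C_P ,
\]
which is homogeneous of degree $j-|\beta|$. If the type of $x\in V^r$ agrees with $\tau_c$ on the old lower layers, then
\[
G\circ x=\sum_a(A_a\circ x)(A'_a\circ x)+\sum_\beta z^\beta\,(C_{c,\beta}\circ x).
\]
Hence $\Omega_c$ is a union of classes of the new tower. Choose one of them by Lemma~\ref{lem:split}.
\end{proof}

\subsection{Counting monochromatic subspaces}

We use the generalized von Neumann inequality (see \cite{GW}). Suppose that, for each point of $\PG(r,q)$, the other points can be covered by $s+1$ subspaces that miss it. Let $a$ range over representatives of the points, and let $f_a$ be bounded functions on an $\F_q$-vector space. Then
\begin{equation}\label{eq:gvn}
\Bigl|\E_{z_1,\dots,z_t}\prod_af_a(a_1z_1+\dots+a_tz_t)\Bigr|\le\min_a\|f_a\|_{U^{s+1}} .
\end{equation}
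The hypothesis holds in both of our situations. On a line over $\F_p$ there are $p=s+1$ other points. In the Fano plane, any three lines that miss a point cover the other six points.

\begin{lemma}\label{lem:dichotomy}
There are constants $C_0$ and $C_1$ with the following property. Consider a state whose tower is $(B_1,L)$-regular, with $L\ge C_1\log k$ and $|Z|\ge2$. Then one of the following holds for some color $c$.
\begin{enumerate}
\item[(a)] Some nonempty class $\Omega'\subseteq V^r$ has $\Phi_c(\Omega')\ge\Phi_c(\Omega_c)+w^{r+1}$.
\item[(b)] For some $v\in\Lambda$, the function $g_v=1_{S_c}-\alpha_c(\Omega_c,v)$ satisfies $|\cU_{X_v}(g_v)|\ge k^{-C_0}$, where $X_v$ is the atom that contains $x(v)$ for all $x\in\Omega_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|Z|\ge2$, some color $c$ has density at least $1/(2k)$ in $Z$. Write $\alpha_v=\alpha_c(\Omega_c,v)$. By Lemma~\ref{lem:sample}(a), $\alpha_v$ is the density of $S_c$ in $X_v$ up to $O(p^{-L})$, and the same is true for every other class.

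\emph{Case 1: $\alpha_{v_0}<1/(4k)$ for some $l$ and some $v_0\in\Lambda_l$.}
Choose $v_i\in\Lambda_i$ uniformly and independently for $1\le i\le l$. Define a linear map $T$ on $\F_q^r$ by
\[
Te_i=v_i\quad(i<l),\qquad
Te_l=\begin{cases}v_l,&v_l\ne v_0,\\0,&v_l=v_0,\end{cases}\qquad
Te_i=0\quad(i>l).
\]
Let $\Omega'=\Omega(\tau_c\circ T)$. This class is nonempty, since it contains $x\circ T$ for $x\in\Omega_c$. Its atom at $v$ is $X_{Tv}$, where $X_0=Z$.

If $v\in\Lambda_i$ with $i<l$, then $Tv$ is uniform on $\Lambda_i$. So the $i$th term of $\Phi_c$ is unchanged in expectation, up to $O(p^{-L})$. If $v\in\Lambda_l$, then $Tv=Te_l$. So in expectation the $l$th term has $X_{v_0}$ replaced by $Z$. The later terms lose at most $2w^{l+1}$ in total. Hence
\[
\E\,\Phi_c(\Omega')-\Phi_c(\Omega_c)\ge w^lq^{-r}\Bigl(\frac1{4k^2}-\frac1{16k^2}\Bigr)-2w^{l+1}-O(p^{-L})=4w^{l+1}-O(p^{-L}).
\]
This gives (a) if $C_1$ is large enough.

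\emph{Case 2: $\alpha_v\ge1/(4k)$ for all $v\in\Lambda$.}
Pull $\tau_c$ back along the projection $\F_q^{r+L}\to\F_q^r$, and choose $(x,u)\in V^r\times V^L$ uniformly from the class of the resulting type. For $z_1,\dots,z_t\in\F_q^L$, consider the linear map
\[
(v,\lambda)\longmapsto x(v)+u(v_1z_1+\dots+v_rz_r+\lambda z_t).
\]
It cannot send all the representatives of the points of $\PG(r,q)$ into $S_c$. Otherwise it would be injective, because $0\notin S_c$, and its image would be a monochromatic subspace. So the product of the corresponding indicators is identically zero.

Let $\varphi_v$ be the flat $(x(v),u)\in\Fl_L(X_v)$. Average the product over $z_1,\dots,z_t$, and replace the factors indexed by $(v,\lambda)$, $v\in\Lambda$, one at a time by the constants $\alpha_v$. By \eqref{eq:gvn},
\[
\E_z\,1_{S_c}(u(z))\prod_{v\in\Lambda}\alpha_v^q\le q\sum_{v\in\Lambda}\|g_v\circ\varphi_v\|_{U^{s+1}} .
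\]
Now average over $(x,u)$. By Lemma~\ref{lem:sample}(a), the vector $u(z)$ is almost uniform on $Z$ for $z\ne0$, and $\varphi_v$ is almost uniform on $\Fl_L(X_v)$. The left side has mean at least $(1/(2k)-O(p^{-L}))(4k)^{-q|\Lambda|}$. So for some $v$ the mean of $\|g_v\circ\varphi\|_{U^{s+1}}$ over $\Fl_L(X_v)$ is at least $k^{-O(1)}$. H\"older's inequality and Lemma~\ref{lem:sample}(c) give (b).
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorems~\ref{thm:lines} and~\ref{thm:poly}]
Theorem~\ref{thm:lines} for $p=2$ is Schur's bound, so we may work in one of our two situations. Put
\[
\delta=k^{-C_0},\qquad\gamma=\kappa(\delta/4)/4,\qquad B=\max(B_1,B_2),\qquad J=\lceil w^{-r-1}\gamma^{-2}\rceil+1,
\]
and let $L=\lceil C_2\log(k/\gamma)\rceil$ for a sufficiently large constant $C_2$. Start from the empty tower, with $\Omega_c=V^r$ for all $c$, and try to perform $J$ rounds of the following procedure.

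First apply Lemma~\ref{lem:reduce} to combinations that violate $(B,L)$-regularity, until none is left. Then, provided $|Z|\ge2$, apply Lemma~\ref{lem:dichotomy}. In case (a), replace $\Omega_c$ by $\Omega'$. In case (b), Theorem~\ref{thm:relative} gives a polynomial $G$ of degree at most $s$ with $|\E_{X_v}g_v\,e(G)|\ge\gamma$. By Lemma~\ref{lem:sample}(a),
\[
\bigl|\E_{x\in\Omega_c}\,g_v(x(v))\,e(G(x(v)))\bigr|\ge\gamma/2 .
\]
Add the homogeneous parts of $G$ of positive degree to the tower. The value $G(x(v))$ is constant on each new class. By Cauchy--Schwarz, the numbers $\alpha_c(\Omega',v)$ for the new classes $\Omega'\subseteq\Omega_c$ have variance at least $\gamma^2/4$. Choose a new class for every color by Lemma~\ref{lem:split}.

In both cases the potential increases by at least $w^{r+1}\gamma^2$. It cannot exceed $1$, so it is impossible to complete $J$ rounds.

Let $M_j$ be the total number of polynomials ever placed in layer $j$. Each use of Lemma~\ref{lem:reduce} on layer $i$ deletes a polynomial from that layer, so there are at most $M_i$ such uses. Therefore
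\[
M_j\le J+\sum_{i>j}M_i\bigl(2(M_i+\dots+M_s+L)^B+O(k)\bigr).
\]
Downward induction on $j$ shows that every regularization terminates, and that
\[
m:=M_1+\dots+M_s\le(J+L+k)^{O(1)}\le(k/\gamma)^{O(1)} .
\]
So the procedure must stop at a regular tower with $Z=\{0\}$. By Lemma~\ref{lem:count}(a), $Z$ has at least a constant times $p^{n-m}$ elements. Hence $n\le m+O(1)$, and
\[
R_p(t;k)\le(k/\gamma)^{O(1)} .
\]
In general $1/\gamma\le\exp(C(\log k)^C)$, which proves Theorem~\ref{thm:lines}. If $s=2$, that is, if $(p,t)$ is $(3,2)$ or $(2,3)$, then $1/\gamma\le k^{O(1)}$. This proves Theorem~\ref{thm:poly}, the upper bounds on $\chi$ being those of \cite{BCR}.
\end{proof}

\section{General fields and subspaces}\label{sec:general}

Now let $q$ be any power of a prime $p$, let $t\ge2$, and let $V=\F_q^n$. Implied constants depend on $q$ and $t$. Put $s=(q^t-1)/(q-1)-2$. Then \eqref{eq:gvn} holds, since the other points can be covered one at a time. We use the multilinear inverse theorem of Gowers and Mili\'cevi\'c, which is valid in every characteristic.

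\begin{theorem}[\cite{GM}; see also \cite{Mil24}]\label{thm:GM}
For every prime $p$ and every $d\ge1$ there is an $h$ with the following property. If $f$ is a bounded function on a finite $\F_p$-vector space and $\|f\|_{U^{d+1}}\ge\delta$, then some $d$-linear form $\beta$ satisfies
\[
\bigl|\E\,\partial_{u_1}\cdots\partial_{u_d}f(x)\,e(\beta(u_1,\dots,u_d))\bigr|\ge1/\twr_h(2/\delta).
\]
\end{theorem}

\begin{lemma}\label{lem:local}
There are positive constants $a_0,c_0,h_0$ with the following property. Let $X$ be a coset of an $\F_q$-subspace $W$ of dimension $a\ge a_0$, and let $g$ be bounded with $\|g\|_{U^{s+1}(X)}\ge\delta$. Then $X$ has a partition into cosets $Y$ of $\F_q$-subspaces of dimension at least $a^{c_0}$, such that the mean of $|\E_Yg|$, weighted by $|Y|$, is at least $1/\twr_{h_0}(2/\delta)$.
\end{lemma}

\begin{proof}
Suppose that $\|g\|_{U^{d+1}(X)}\ge\delta$ with $1\le d\le s$. Theorem~\ref{thm:GM} gives an $\F_p$-multilinear form $\beta$ on $W^d$ with correlation at least $\delta'=1/\twr_h(2/\delta)$.

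Suppose that $\beta$ vanishes on $(W')^d$, where $W'$ is an $\F_q$-subspace of dimension $b$. Its vanishing on $(W'+\F_qy)^d$ amounts to $O((b+1)^d)$ equations in $y$ over $\F_p$, each of degree at most $d$ and without constant term. By the Chevalley--Warning theorem, they have a nonzero solution in a complement of $W'$ as long as $a-b$ exceeds a constant times $(b+1)^d$. So for large $a$ we can choose $W'$ of dimension at least $a^{1/(2d)}$.

In the correlation, translate $x,u_1,\dots,u_d$ by independent uniform elements $z_0,z_1,\dots,z_d$ of $W'$. Since $\beta(z_1,\dots,z_d)=0$, every term in the expansion of $\beta(u_1+z_1,\dots,u_d+z_d)$ omits some $z_i$. By \eqref{eq:box}, the mean of $\|g\|_{U^d(Y)}$ over the cosets $Y$ of $W'$ in $X$ is at least $\delta'$. So a proportion at least $\delta'/2$ of them have norm at least $\delta'/2$.

Start with $d=s$, and repeat the argument inside each of these cosets with $d-1$ in place of $d$. After $s$ steps we reach $\|g\|_{U^1(Y)}=|\E_Yg|$.
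\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We repeat the iteration of Section~\ref{sec:ramsey} with a subspace in place of a tower. A state now consists of a nonzero $\F_q$-subspace $W$ and, for each color, a coset $\Omega_c$ of $W^r$. Atoms are cosets of $W$, types are linear maps $\F_q^r\to V/W$, and $Z=W$. For $v\neq0$ and $x$ uniform on a coset of $W^r$, the vector $x(v)$ is exactly uniform on its atom.

The proof of Lemma~\ref{lem:dichotomy} then applies without error terms, with $u$ a fixed basis of $W$. Either the potential can be increased by $w^{r+1}$ without changing $W$, or $\|g_v\|_{U^{s+1}(X_v)}\ge k^{-O(1)}$ for some $c$ and $v$.

In the second case, partition $X_v$ by Lemma~\ref{lem:local}, and let $W_Y$ be the subspace of which the cell $Y$ is a coset. The sets $x+W_Y^r$, where $x\in\Omega_c$ and $x(v)\in Y$, partition $\Omega_c$. The resulting variance at $v$ is at least $\gamma^2$, where $\gamma=1/\twr_{O(1)}(k)$. By Lemma~\ref{lem:split}, one of these sets increases $\Phi_c$ by at least $w^{r+1}\gamma^2$. Replace $W$ by its subspace $W_Y$, and refine the cosets of the other colors by Lemma~\ref{lem:split}.

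As before, it is impossible to complete $J=\lceil w^{-r-1}\gamma^{-2}\rceil+1$ rounds. Starting from $W=V$, after $i$ rounds we have $\dim W\ge n^{c_0^i}$, and a further round is possible while $\dim W\ge a_0$. Hence $n^{c_0^J}<a_0$, which gives $n\le\twr_{O(1)}(k)$.
\end{proof}

\section{Further directions}\label{sec:further}

\subsection{Lines over prime fields}

The bound $R_p(2;k)\le(k/\gamma)^{O(1)}$ depends polynomially on the correlation in the inverse theorem. So polynomial bounds in the inverse theorem for $U^p(\F_p^n)$ would give $\chi_p(n)\ge n^c$ for every prime $p$. Reaching the exponent $1$ would need new ideas, because our regularization loses a power.

\begin{problem}
Is $\chi_3(n)=n^{1-o(1)}$? Is $\chi_2(3;n)=n^{1-o(1)}$?
\end{problem}

The question from \cite{BCR} of whether $\chi_2(n)=\Theta(n)$ remains open. The triangle Ramsey numbers are now known to be $k^{\Theta(k)}$ (a result of OpenAI; see \cite{Steiner}). A lower bound of larger order than $n/\log n$ therefore cannot come from those numbers alone.

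\subsection{Small characteristic}

For the remaining pairs $(q,t)$, polynomials of degree at least the characteristic are involved. Theorem~\ref{thm:LZ} does not cover them, and a nonclassical polynomial cannot simply be reassembled from its factors as in \eqref{eq:formula}.

\begin{problem}
Is $R_q(t;k)$ bounded by a polynomial in $k$ for all fixed $q$ and $t$?
\end{problem}

\end{document}
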